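\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Embedding $\ell_p^d$ into $\ell_1^{O(d)}$ with a deterministic point set, $1<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study almost isometric embeddings of $\ell_p^d$ into $\ell_q^N$ for $0<q<p<2$. Johnson and Schechtman proved in 1982, by a random construction, that $N$ can be proportional to $d$ when $q\le1$. We attain this optimal order with a \textit{deterministic} polynomial-time construction, for all fixed $0<q<p<2$ and every fixed distortion $1+\varepsilon$.

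Our matrices are built from the point set associated with Weil's exponential sum estimate, whose Gram matrices are close to the identity. We show that for $p<2$ this quadratic information, combined with expander graphs, controls the whole distribution of every linear form. We first prove a stability estimate and then convergence to the $p$-stable law, both uniformly in the dimension. As consequences we obtain $O(d)$ points with small half-space discrepancy for product stable measures and, for every $1<r<2$, explicit subspaces of proportional dimension on which the normalized $\ell_1$ and $\ell_r$ norms are equivalent.
\end{abstract}

\section{Introduction}

Many problems in approximation theory, convex geometry and algorithm design require replacing an integral norm on a $d$-dimensional space of functions by an average over few points. Random points often do this with a number of samples of optimal order. However, the guarantee then holds only with high probability, and in general no efficient way is known to test a given sample.

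A basic instance concerns the spaces $\ell_p^d$. If $Y^1,\ldots,Y^d$ are independent copies of a symmetric $p$-stable random variable, then $\sum_i x_iY^i$ has the law of $\|x\|_pY^1$. Hence $\ell_p^d$ is isometric to a subspace of $L^q$ for $q<p\le2$, and sampling gives embeddings into $\ell_q^N$. For $p=2$ and $q=1$, Figiel, Lindenstrauss and Milman \cite{FLM} and Kashin \cite{Kashin} showed that $N=O(d)$ suffices. For $p<2$ and $q\le1$, the corresponding theorem, with distortion $1+\varepsilon$, is due to Johnson and Schechtman \cite{JS}. See \cite{Pisier,BLM} for extensions and \cite{JSsurvey} for a survey. All of these proofs are probabilistic, and finding explicit embeddings of the same quality is a long-standing problem.

Most work on this problem treats $p=2$. Indyk \cite{Indyk} constructed almost isometric embeddings with $N=d\,2^{(\log\log d)^{O(1)}}$. Guruswami, Lee and Razborov \cite{GLR} obtained $N=O(d)$ with distortion $(\log d)^{O(\log\log\log d)}$, and Indyk and Szarek \cite{IS} obtained $N=O(d)$ with distortion $1+\varepsilon$ from $d^{\gamma}$ random bits, for any $\gamma>0$. For $p<2$, Kane, Nelson and Woodruff \cite{KNW} proved that bounded independence approximately preserves the law of $\sum_ix_iY^i$. This leads to sample sets of size polynomial in $d$, with an exponent that grows with the accuracy. Guruswami, Manohar and Mosheiff \cite{GMM} constructed subspaces of proportional dimension on which the normalized $\ell_1$ and $\ell_r$ norms are equivalent, for $r$ below some constant $r_0<2$. Their result does not provide copies of $\ell_p^d$. We know of no earlier deterministic polynomial-time embedding of $\ell_p^d$ into $\ell_1^{O(d)}$ with bounded distortion, for any $1<p<2$.

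Our purpose is to give such a construction. For fixed $0<q<p<2$ and $\varepsilon>0$, we compute in time polynomial in $d$ a matrix $\bA$ with $N\le C(p,q,\varepsilon)\,d$ rows such that, after scaling,
\begin{equation}\label{eq:goal}
(1-\varepsilon)\|x\|_p\le\|\bA x\|_q\le(1+\varepsilon)\|x\|_p\qquad\text{for all }x\in\R^d .
\end{equation}
Since $N\ge d$ is necessary, the order is optimal. The case $p=2$ is not covered.

One step of the construction uses an idea that Zhou, Narayan and Xu \cite{ZNX} used for least squares approximation. On the points $(j,j^2,\ldots,j^m)/M$, Weil's estimate makes every entry of a Gram matrix nearly correct, and Gerschgorin's theorem then puts the matrix close to the identity. We apply this to functions describing rare jumps instead of Chebyshev polynomials. A stable variable is a superposition of such jumps, and for $p<2$ only a bounded range of jump sizes matters for each coordinate of $x$. Second moments control the jumps outside this range, and they show that jumps inside it seldom coincide. Two further tools bring the size down to $O(d)$: the barrier method of Batson, Spielman and Srivastava \cite{BSS}, and lossless expanders \cite{CRVW,GUV}.

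Section 2 introduces the discrete norms, the deterministic points and the graphs that we need. Section 3 constructs the matrix. In Section 4 we prove stability and convergence, deduce \eqref{eq:goal}, and give two further consequences. Section 5 contains concluding remarks.

\section{Discrete norms and deterministic points}

For a vector $x$ we write $\|x\|_r=(\sum_i|x_i|^r)^{1/r}$. For a function $f$ on a finite set, $\E f$ is its average and $\|f\|_{L^r}=(\E|f|^r)^{1/r}$. The spectral norm of a matrix is denoted by $|||\cdot|||$. Point sets may contain repetitions.

Throughout, $0<p<2$ is fixed and
\[
s:=1+p/2,\qquad\text{so that}\qquad\max(1,p)<s<2 .
\]
In statements about running time we take $p$ rational and count bit operations. The letter $C$ denotes constants that depend only on $p$ and on the exponent $r$ under discussion.

\subsection{Stable laws}

Since $p<2$, the number $c_p=\int_0^\infty(1-\cos w^{-1/p})\,dw$ is finite, and a change of variables gives
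\begin{equation}\label{eq:levy}
\int_{\R}g_\theta(y)\,dy=c_p|\theta|^p,\qquad g_\theta(y):=e^y\big(1-\cos(\theta e^{-y/p})\big).
\end{equation}
We normalize the symmetric $p$-stable variable $Y$ to have characteristic function $\exp(-c_p|\theta|^p)$. One may think of $Y$ as a sum of jumps $\pm w^{-1/p}$ occurring at rate $dw$. This representation also underlies the probabilistic proof in \cite{Pisier}.

\subsection{Deterministic points}

For a prime $M>m$ let
\[
\Theta_M^m:=\Big\{\big(\{j/M\},\{j^2/M\},\ldots,\{j^m/M\}\big):\ j=0,\ldots,M-1\Big\}\subset[0,1)^m,
\]
where $\{\cdot\}$ is the fractional part. These points go back to Korobov. The grid of \cite{ZNX} is their image under the coordinatewise map $y\mapsto\cos2\pi y$.

\begin{theorem}[Weil \cite{Weil}]\label{th:weil}
Let $M>m$ be prime and let $f(x)=h_1x+\cdots+h_mx^m$ have integer coefficients, not all divisible by $M$. Then $\big|\sum_{j=0}^{M-1}e^{2\pi if(j)/M}\big|\le(m-1)\sqrt M$.
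\end{theorem}

We use it through the following classical consequence (cf.\ \cite{DP}).

\begin{lemma}\label{le:box}
Let $J\subset[0,1)^m$ be a product of intervals, at most $\nu$ of which differ from $[0,1)$. The fraction of $\Theta_M^m$ lying in $J$ differs from the volume of $J$ by at most $m(2+\log M)^\nu/\sqrt M$.
\end{lemma}

\begin{proof}
Each proper interval corresponds to a set of consecutive residues modulo $M$. Expand its indicator in the characters of $\Z_M$. The constant coefficient is within $1/M$ of the length of the interval. The coefficient with index $0<|h|\le M/2$ has modulus at most $1/(2|h|)$, so all the moduli sum to at most $2+\log M$. Multiply these expansions and average over the grid. The constant term is within $\nu/M$ of the volume. By Theorem \ref{th:weil}, the other terms contribute at most $(m-1)(2+\log M)^\nu/\sqrt M$.
\end{proof}

\subsection{Expander graphs}

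We quote two explicit constructions.

\begin{theorem}[Margulis, Gabber and Galil; see \cite{GG,HLW}]\label{th:gg}
Let $L\ge1$ and $V=\Z_L^2$. Let $Q$ be a power of $2^{18}$ and $\lambda=Q^{-1/18}$. One can compute in time polynomial in $L$ and $Q$ permutations $\tau_e$ of $V$, indexed by $e\in\F_Q$, such that the operator $(Pf)(v)=Q^{-1}\sum_ef(\tau_ev)$ satisfies
\[
\|Pf-\E f\|_{L^2}\le\lambda\|f\|_{L^2}\qquad\text{for all }f:V\to\R .
\]
\end{theorem}

The cited result gives eight permutations and the bound $5\sqrt2/8$. The form above follows by taking all compositions of a fixed length, because $(5\sqrt2/8)^6<1/2$.

\begin{theorem}[Guruswami, Umans and Vadhan \cite{GUV}]\label{th:guv}
Fix $\alpha>0$. Given $2\le K\le b$ and $0<\eta<1$, one can compute in time polynomial in $b$ and $1/\eta$ a simple bipartite graph with $b$ left vertices, all of degree $D_1=O\big((\eta^{-1}\log^2b)^{1+1/\alpha}\big)$, and at most $D_1^2K^{1+\alpha}$ right vertices, in which every set $T$ of at most $K$ left vertices has at least $(1-\eta)D_1|T|$ neighbors.
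\end{theorem}

\section{Construction of the matrix}

\subsection{Sampling rare jumps}\label{sec:jumps}

Let $\pi_1,\ldots,\pi_m\in(0,1/2]$ be rational numbers with minimum $\pi_*$. For $\by\in[0,1)^m$ let $\xi_\rho(\by)$ equal $1$ if $y^\rho<\pi_\rho/2$, equal $-1$ if $\pi_\rho/2\le y^\rho<\pi_\rho$, and vanish otherwise. The $2m+1$ functions
\begin{equation}\label{eq:basis}
1,\qquad\frac{\xi_\rho}{\sqrt{\pi_\rho}},\qquad\frac{|\xi_\rho|-\pi_\rho}{\sqrt{\pi_\rho(1-\pi_\rho)}}\qquad(1\le\rho\le m)
\end{equation}
are orthonormal for Lebesgue measure. The next proof combines the argument of \cite{ZNX} with the upper barrier of \cite{BSS}. Using only one barrier keeps all weights equal.

\begin{lemma}\label{le:gram}
Let $0<\delta\le1/8$ be rational and $n\ge(2m+1)/\delta^2$. One can select points $\by_1,\ldots,\by_n$ of a grid $\Theta_M^m$ such that
\begin{equation}\label{eq:bessel}
\frac1n\sum_{v=1}^nf(\by_v)^2\le(1+5\delta)\int f^2
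\end{equation}
for all $f$ in the span of \eqref{eq:basis}. The time is polynomial in $n$, $1/\pi_*$ and the length of the data.
\end{lemma}

\begin{proof}
Let $\Phi(\by)$ be the column vector of the functions \eqref{eq:basis}, and let $\mathbf G$ be the average of $\Phi\Phi^\top$ over $\Theta_M^m$. Each entry of $\Phi\Phi^\top$ is a combination of at most nine indicators as in Lemma \ref{le:box}, with $\nu=2$ and coefficients of modulus at most $1/\pi_*$. Gerschgorin's theorem gives
\[
|||\mathbf G-\bI|||\le(2m+1)\,\frac{9m(2+\log M)^2}{\pi_*\sqrt M}\le\delta
\]
for a prime $M$ of size polynomial in $m$, $1/\pi_*$ and $1/\delta$.

We select points one at a time. Let $\mathbf S$ be the sum of $\Phi\Phi^\top$ over the points selected so far. We maintain a number $u$ such that $u\bI-\mathbf S$ is positive definite and $\tr(u\bI-\mathbf S)^{-1}\le\delta$. Initially $\mathbf S=0$ and $u=(2m+1)/\delta$.

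Put $\gamma=1+4\delta$ and $\mathbf W=((u+\gamma)\bI-\mathbf S)^{-1}$. The resolvent identity gives
\begin{equation}\label{eq:resolvent}
\tr\mathbf W+\gamma\tr\mathbf W^2\le\tr(u\bI-\mathbf S)^{-1}\le\delta .
\end{equation}
Hence the grid average of
\begin{equation}\label{eq:score}
\Phi^\top\mathbf W\Phi+\frac{\Phi^\top\mathbf W^2\Phi}{\gamma\tr\mathbf W^2}
\end{equation}
is at most $(1+\delta)(\delta+1/\gamma)\le1$. Select a point where \eqref{eq:score} is at most $1$. Since $\Phi\ne0$, we have $\Phi^\top\mathbf W\Phi<1$ there, so $(u+\gamma)\bI-\mathbf S-\Phi\Phi^\top$ is positive definite. By the Sherman--Morrison formula and \eqref{eq:resolvent}, its inverse has trace
\[
\tr\mathbf W+\frac{\Phi^\top\mathbf W^2\Phi}{1-\Phi^\top\mathbf W\Phi}\le\tr\mathbf W+\gamma\tr\mathbf W^2\le\delta .
\]
We may therefore continue with $u+\gamma$ in place of $u$. After $n$ steps, $|||\mathbf S|||\le(2m+1)/\delta+n\gamma\le n(1+5\delta)$, which is \eqref{eq:bessel}.

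Finally, $\Phi$ is a rational vector multiplied by a fixed diagonal matrix whose square is rational. Thus \eqref{eq:score} is rational and can be computed exactly in polynomial time.
\end{proof}

The constant function belongs to \eqref{eq:basis}, so this one-sided estimate also carries two-sided information.

\begin{corollary}\label{co:jumps}
Let $\E$ denote the average over the points of Lemma \ref{le:gram}, and let $a_\rho\in\R$.
\begin{itemize}
\item[(a)] For $0<r\le2$ we have $\E\big|\sum_\rho a_\rho\xi_\rho\big|^r\le2\sum_\rho\pi_\rho|a_\rho|^r$.
\item[(b)] If $\Pi:=\sum_{\rho:\,a_\rho\ne0}\pi_\rho\le1$, then
\[
\Big|\E\Big(1-\cos\sum_\rho a_\rho\xi_\rho\Big)-\sum_\rho\pi_\rho(1-\cos a_\rho)\Big|\le2\Pi^2+24\sqrt\delta .
\]
\end{itemize}
\end{corollary}

\begin{proof}
(a) The case $r=2$ follows from \eqref{eq:bessel}. In particular $\E|\xi_\rho|\le2\pi_\rho$, which settles $r\le1$ by subadditivity. The cases $r=1,2$ hold for complex coefficients too, so the Riesz--Thorin theorem gives $1<r<2$.

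(b) Let $f$ be in the span of \eqref{eq:basis}, with $\int f=0$ and $\int f^2\le1$. Applying \eqref{eq:bessel} to $1\pm\sqrt\delta f$ gives $1\pm2\sqrt\delta\,\E f\le(1+5\delta)(1+\delta)$. Hence $|\E f|\le4\sqrt\delta$.

Put $Z=\sum_{a_\rho\ne0}|\xi_\rho|$ and $Z'=\sum_\rho(1-\cos a_\rho)|\xi_\rho|$. Their variances under Lebesgue measure are at most $1$ and $4$. Therefore
\[
\E Z\ge\Pi-4\sqrt\delta,\qquad\Big|\E Z'-\sum_\rho\pi_\rho(1-\cos a_\rho)\Big|\le8\sqrt\delta .
\]
Also $\E Z^2\le(1+5\delta)(\Pi+\Pi^2)\le\Pi+\Pi^2+4\sqrt\delta$, so $\E Z(Z-1)\le\Pi^2+8\sqrt\delta$. The functions $Z'$ and $1-\cos\sum a_\rho\xi_\rho$ agree where $Z\le1$, and both lie in $[0,2Z]$ elsewhere. They thus differ by at most $2Z(Z-1)$, and (b) follows.
\end{proof}

\subsection{Compression of sparse vectors}

We shall need about $\log d$ jump sizes. One function $\xi_\rho$ for each coordinate and each size would give $m\asymp d\log d$. Frequent jumps, however, matter only for the few large coordinates of $x$, so for these jumps we compress $x$ first. We begin by choosing signs with the trace method.

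\begin{lemma}\label{le:sign}
Fix an integer $\ell\ge1$. Given a simple bipartite graph with $n$ vertices and degrees at most $\Delta$, one can assign signs to its edges in polynomial time so that the signed biadjacency matrix $\mathbf F$ satisfies $|||\mathbf F|||^2\le8\ell^2\Delta\,n^{1/\ell}$.
\end{lemma}

\begin{proof}
We may assume $1\le\Delta\le n$. Let $m$ be the number of edges. For $\by\in[0,1)^m$, give the $i$th edge the sign $+1$ if $y^i<1/2$ and $-1$ otherwise. Let $t(\by)$ be the trace of the $2\ell$th power of the signed adjacency matrix. Then $|||\mathbf F|||^{2\ell}\le t(\by)$.

The integral of $t$ counts closed walks of length $2\ell$ that use every edge an even number of times. Such a walk has at most $\ell$ steps along new edges, with at most $\Delta$ choices each, and at most $\ell$ choices at every other step. Hence $\int t\le n(2\ell)^{2\ell}\Delta^\ell$.

Moreover, $t$ is a signed sum of at most $n(2\Delta)^{2\ell}$ indicators as in Lemma \ref{le:box}, with $\nu=2\ell$. For a prime $M$ of polynomial size, its average over $\Theta_M^m$ is therefore at most $1+\int t$. A grid point minimizing $t$ has $t\le2n(2\ell)^{2\ell}\Delta^\ell$, as required.
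\end{proof}

Let $T$ be a set of columns of a matrix. A \textit{collision row} for $T$ is a row with at least two nonzero entries in these columns. The next construction places copies of a small lossless expander inside a large spectral expander, in the spirit of \cite{CRVW,Golowich,CRT}. For the use of expanders as restricted isometries in $\ell_r$, see \cite{BGIKS,AGR,GMM}. The signs allow us to reach every exponent below $2$.

\begin{lemma}\label{le:compress}
There is $c=c(p)\ge1$ with the following property. Given integers $d\ge1$ and $u\ge2$, one can compute in time polynomial in $d$ and $u$ a matrix $\bB$ with entries $0,\pm1$, with $d$ columns and at most $4d/u+u^c$ rows. All columns have the same number $D\le u^c$ of nonzero entries, and each row has at most $u^c$. For every set $T$ of at most $d/u^c$ columns,
\begin{itemize}
\item[(a)] at most $D|T|/u$ nonzero entries of these columns lie in collision rows for $T$;
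\item[(b)] if $z$ is supported on $T$ and $\|z\|_\infty\le1$, then the sum of $|(\bB z)_\rho|^s$ over the collision rows $\rho$ is at most $CD|T|/u$.
\end{itemize}
\end{lemma}

\begin{proof}
\textit{The local matrix.} Fix an integer $j$ with $j(2-s)\ge4$, and put $D_0=u^j$ and $\eta=D_0^{-j}$. For a power $Q$ of $2^{18}$, put $\lambda=Q^{-1/18}$, $b=Q^2$ and $K=\lambda b=b^{35/36}$. Theorem \ref{th:guv} with $\alpha=1/70$ gives a graph of left degree $D_1=O((\eta^{-1}\log^2b)^{71})$ with at most $D_1^2b^{71/72}$ right vertices. We can choose $Q\le u^C$ so large that
\[
\lambda\le D_0^{-2},\qquad D_1^2b^{71/72}\le\frac b{uD_0}.
\]
Split the right vertices into vertices of degree at most $\Delta=uD_0D_1$. This adds at most $bD_1/\Delta=b/(uD_0)$ vertices and preserves the expansion. Apply Lemma \ref{le:sign} with $\ell=\ell(p)$ so large that $(2b)^{1/\ell}\le u$. We obtain a matrix $\mathbf F$ with columns indexed by $\F_Q^2$, with at most $2b/(uD_0)$ rows, and with
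\begin{equation}\label{eq:F}
|||\mathbf F|||^2\le Cu\Delta=Cu^2D,\qquad D:=D_0D_1 .
\end{equation}

\textit{The global matrix.} Let $L=\lceil\sqrt{d/b}\,\rceil$, and take $V$, $\tau_e$, $P$ from Theorem \ref{th:gg}. The set $V\times\F_Q^2$ has $d'$ elements, where $d\le d'\le2d+2b$. Fix $D_0$ distinct elements $\iota\in\F_Q$. For each of them, partition $V\times\F_Q^2$ into the fibers of the map
\[
(v,e,e')\longmapsto\tau_{e+\iota e'}\,v .
\]
Each fiber is in bijection with $\F_Q^2$ through $(e,e')$. Let $\bB$ apply $\mathbf F$ on every fiber of every partition and stack the results, and keep $d$ of the $d'$ columns. There are $D$ nonzero entries in each column, at most $\Delta$ in each row, and at most $2d'/u\le4d/u+2b$ rows. Choose $c=c(p)$ with $u^c\ge\max(2b,\Delta,\lambda^{-3})$.

\textit{Heavy fibers.} Let $|T|\le d/u^c$, so that $\mu:=|T|/d'\le\lambda^3$. Call a fiber heavy if it contains more than $K$ elements of $T$, and light otherwise. The heavy fibers of the partition $\iota$ form a set $E_\iota\subset V$ of density at most $\mu/\lambda$. For $\iota\ne\iota'$, the pair $(e+\iota e',e+\iota'e')$ is uniformly distributed on $\F_Q^2$. The fraction of elements lying in heavy fibers of both partitions is therefore
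\[
\E\big(P1_{E_\iota}\cdot P1_{E_{\iota'}}\big)\le(\mu/\lambda)^2+\lambda^2(\mu/\lambda)\le2\lambda\mu .
\]
Let $n_i$ be the number of heavy fibers containing $i$. Since $n_i\le1+\binom{n_i}2$,
\begin{equation}\label{eq:heavy}
\sum_{i\in T}n_i\le|T|+\binom{D_0}2\,2\lambda|T|\le2|T| .
\end{equation}

\textit{Proof of (a).} By \eqref{eq:heavy}, at most $2D_1|T|=2D|T|/D_0$ entries of the columns $T$ lie in rows of heavy fibers. Suppose a light fiber meets $T$ in $T'$. By expansion, the number of entries of $T'$ in its rows exceeds the number of rows that they meet by at most $\eta D_1|T'|$. Hence at most $2\eta D_1|T'|$ of them lie in collision rows. All light fibers together contribute at most $2\eta D|T|$ entries. As $2/D_0+2\eta\le1/u$, this proves (a).

\textit{Proof of (b).} Let $y$ and $y'$ be the restrictions of $\bB z$ to the collision rows of the heavy and of the light fibers. The counts just made, together with \eqref{eq:F} and \eqref{eq:heavy}, give
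\begin{align*}
\|y\|_1&\le2D_0^{-1}D|T|,&\|y\|_2^2&\le Cu^2D|T|,\\
\|y'\|_1&\le2\eta D|T|,&\|y'\|_2^2&\le Cu^2D_0D|T| .
\end{align*}
H\"older's inequality $\|y\|_s^s\le\|y\|_1^{2-s}\|y\|_2^{2(s-1)}$ now yields
\[
\|y\|_s^s+\|y'\|_s^s\le Cu^2\big(D_0^{-(2-s)}+\eta^{2-s}D_0\big)D|T|\le CD|T|/u ,
\]
because $D_0^{-(2-s)}\le u^{-4}$ and $\eta^{2-s}\le D_0^{-4}$.
\end{proof}

\subsection{Algebraic formulation}\label{sec:matrix}

Let $\kappa=\kappa(p)$ be the reciprocal of an integer, with $8c\kappa\le\min(1,s/p-1)$. The construction has four positive integer parameters $H,k,U,R$, independent of $d$ and subject to
\begin{equation}\label{eq:param}
U\ge\max(9^H,2^{1/\kappa}),\qquad R\ge2\cdot3^H .
\end{equation}

\textit{Scales.} Let $\W$ be the set of integer powers of $1+1/k$ in $[9^{-H}/d,\,3^H]$. For $w\in\W$ with $wd<U$, let $\bB_w$ be the $d\times d$ identity and $D_w=1$. For $wd\ge U$, let $\bB_w$ and $D_w$ be given by Lemma \ref{le:compress} with $u=u_w:=\lfloor(wd)^\kappa\rfloor$. In the latter case
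\begin{equation}\label{eq:uw}
u_w\ge\tfrac12(wd)^\kappa\ge\tfrac12U^\kappa,\qquad u_w^c\le(wd)^{1/2}.
\end{equation}
We call a set $T$ of columns \textit{small for $w$} if $wd<U$ or $|T|\le d/u_w^c$.

Let $I_w$ be the set of rows of $\bB_w$, these sets being disjoint, and put $m=\sum_w|I_w|$. The number of scales with $wd<U$ is bounded independently of $d$. By \eqref{eq:uw}, the sums of $4d/u_w$ and of $u_w^c$ over the other scales are dominated by geometric series. Hence $m=O(d)$.

\textit{Sampling.} For $\rho\in I_w$ put
\[
\pi_\rho=\frac w{kRD_w}\le\frac12 .
\]
Apply Lemma \ref{le:gram} with $\delta=R^{-4}$, taking for $n=L^2$ the least square that is at least $(2m+1)/\delta^2$. Label the selected points by $v\in V=\Z_L^2$, so that each $\xi_\rho$ becomes a function on $V$. To $x\in\R^d$ we associate the function
\begin{equation}\label{eq:X}
X=\sum_{w\in\W}w^{-1/p}\sum_{\rho\in I_w}(\bB_wx)_\rho\,\xi_\rho .
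\end{equation}

\textit{Summation.} Apply Theorem \ref{th:gg} to this $V$, with the least $Q$ for which $\lambda\le R^{-2}$. For $f:V\to\R$ define a function on $\Omega=V\times\F_Q^R\times\{\pm1\}^R$ by
\[
(Sf)(v,e_1,\ldots,e_R,\sigma_1,\ldots,\sigma_R)=\sum_{l=1}^R\sigma_lf(\tau_{e_l}v).
\]
Our matrix is defined by
\[
\bA x:=SX\in\R^\Omega .
\]
For fixed parameters it has $N=n(2Q)^R=O(d)$ rows. Since $1/\pi_*=O(d^{3/2})$, every step takes time polynomial in $d$.

\section{Stability and convergence}

We first bound $\bA$ from above, uniformly in the parameters. We then choose the parameters so that the entries of $\bA x$ approximately follow the stable law.

\subsection{Stability}

For $0<r\le2$, the average of $|\sum_l\sigma_la_l|^r$ over all signs is at most $(\sum_la_l^2)^{r/2}\le\sum_l|a_l|^r$. Each $\tau_{e_l}v$ is uniformly distributed on $V$, so $\|Sf\|_{L^r}^r\le R\|f\|_{L^r}^r$. Corollary \ref{co:jumps}(a) then gives
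\begin{equation}\label{eq:type}
\Big\|S\Big(\sum_\rho a_\rho\xi_\rho\Big)\Big\|_{L^r}^r\le2\sum_{w\in\W}\frac w{kD_w}\sum_{\rho\in I_w}|a_\rho|^r .
\end{equation}

Let $\|x\|_p=1$ and $t_i=|x_i|^p$, so that $\sum_it_i=1$. For $h\in\Z$ put
\[
T_{w,h}=\{i:\ e^h\le t_i/w<e^{h+1}\}.
\]
Define $X_h$ by \eqref{eq:X}, with $x$ replaced at scale $w$ by its restriction to $T_{w,h}$. Then $X=\sum_hX_h$, and the sum is finite.

\begin{lemma}\label{le:gap}
For $0<r<p$ there is $\beta=\beta(p,r)>0$ such that $\|SX_h\|_{L^r}\le Ce^{-\beta|h|}$ for all $h\in\Z$.
\end{lemma}

\begin{proof}
For fixed $h$, an index $i$ lies in $T_{w,h}$ for at most $3k$ scales $w$, and these satisfy $w\le e^{-h}t_i$. Hence
\begin{equation}\label{eq:mass}
\sum_w\frac wk|T_{w,h}|\le3e^{-h},\qquad|T_{w,h}|\le\frac{e^{-h}}w .
\end{equation}

Let $z$ be supported on $T=T_{w,h}$ with $\|z\|_\infty\le1$, and let $0<r'\le s$. The vector $\bB_wz$ has at most $D_w|T|$ nonzero entries, and those outside collision rows have modulus at most $1$. If $T$ is small for $w$, then Lemma \ref{le:compress}(b) and $|y|^{r'}\le1+|y|^s$ give
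\[
\|\bB_wz\|_{r'}^{r'}\le CD_w|T| .
\]
If $T$ is not small, then \eqref{eq:mass} and \eqref{eq:uw} give $e^{-h}>wd/u_w^c\ge(wd)^{1/2}$. In particular $h<0$. Every entry of $\bB_wz$ has modulus at most $u_w^c$, so in this case
\[
\|\bB_wz\|_{r'}^{r'}\le u_w^{2c}D_w|T|\le e^{4c\kappa|h|}D_w|T|\le e^{(s/p-1)|h|/2}D_w|T| .
\]

On $T_{w,h}$ we have $w^{-1/p}|x_i|\le e^{(h+1)/p}$. Insert these bounds into \eqref{eq:type}, with exponent $r$ if $h\ge0$ and exponent $s$ if $h<0$. By \eqref{eq:mass},
\[
\|SX_h\|_{L^r}^r\le Ce^{-(1-r/p)h}\quad(h\ge0),\qquad
\|SX_h\|_{L^s}^s\le Ce^{-(s/p-1)|h|/2}\quad(h<0).
\]
The lemma follows, because $\|\cdot\|_{L^r}\le\|\cdot\|_{L^s}$.
\end{proof}

Summing over $h$ gives the stability result.

\begin{theorem}\label{th:stability}
Let $0<r<p$. For all $d$ and all parameters satisfying \eqref{eq:param},
\[
\|\bA x\|_{L^r}\le C(p,r)\|x\|_p\qquad\text{for all }x\in\R^d .
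\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{le:gap} together with the triangle inequality for $\|\cdot\|_{L^r}$ if $r\ge1$, and for $\|\cdot\|_{L^r}^r$ if $r<1$.
\end{proof}

\subsection{Asymptotic distribution}

\begin{theorem}\label{th:convergence}
Let $\eta>0$ and $\theta_0\ge1$. There are parameters $H,k,U,R$, depending only on $p,\eta,\theta_0$, such that for all $d$,
\[
\big|\E\cos(\theta\bA x)-\exp(-c_p|\theta|^p)\big|\le\eta\qquad\text{whenever }\|x\|_p=1,\ |\theta|\le\theta_0 .
\]
\end{theorem}

\begin{proof}
Implied constants below may depend on $p$ and $\theta_0$, and on $H$ when indicated. They do not depend on $d,x,k,U,R$.

\textit{Step 1: reduction to a bounded range of jumps.} Let $T_w$ be the union of the sets $T_{w,h}$ with $-H\le h<H$. Then $|T_w|\le e^H/w$, so $T_w$ is small for $w$ by \eqref{eq:param} and \eqref{eq:uw}. If $i\in T_w$, then $w\le e^Ht_i$. Summing a geometric series for each $i$ gives
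\begin{equation}\label{eq:window}
\sum_w\frac wk|T_w|\le2e^H .
\end{equation}

Write $\sum_{-H\le h<H}X_h=X'+X''$, where $X''$ consists of the terms indexed by collision rows for the sets $T_w$. Lemma \ref{le:gap} with $r=p/2<1$ gives $\|S(X-X'-X'')\|_{L^r}\le Ce^{-\beta H}$. Identity matrices have no collision rows, and $w^{-1/p}|x_i|\le e^{H/p}$ on $T_w$. Hence \eqref{eq:type}, Lemma \ref{le:compress}(b), \eqref{eq:uw} and \eqref{eq:window} give
\[
\|SX''\|_{L^s}^s=O_H(U^{-\kappa}).
\]
Since $|\cos(a+a')-\cos a|\le2|a'|^r$, we conclude that
\begin{equation}\label{eq:step1}
\E\cos(\theta\bA x)=\E\cos(\theta SX')+O(e^{-\beta rH})+O_H(U^{-\kappa r/s}).
\end{equation}

\textit{Step 2: factorization.} Put $f=\cos(\theta X')$. For fixed $v$, the $R$ summands of $SX'$ are independent and symmetric, so $\E\cos(\theta SX')=\E[(Pf)^R]$. The map $a\mapsto a^R$ is $R$-Lipschitz on $[-1,1]$, and $\E|Pf-\E f|\le R^{-2}$. Therefore
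\begin{equation}\label{eq:step2}
\E\cos(\theta SX')=(1-\psi/R)^R+O(1/R),\qquad\psi:=R\,\E(1-\cos\theta X').
\end{equation}

\textit{Step 3: the exponent.} Every nonzero coefficient of $X'$ belongs to a row $\rho\in I_w$ that meets exactly one column $i\in T_w$, and it equals $\pm w^{-1/p}x_i$. By \eqref{eq:window}, the numbers $\pi_\rho$ of these rows sum to at most $2e^H/R\le1$.

We apply Corollary \ref{co:jumps}(b) to $\theta X'$ and multiply by $R$. As $\sqrt\delta=R^{-2}$, the error is $O_H(1/R)$. Next we extend the resulting sum to all $D_w$ entries of each column $i\in T_w$. By Lemma \ref{le:compress}(a), \eqref{eq:uw} and \eqref{eq:window}, this changes it by $O_H(U^{-\kappa})$. Thus
\begin{align}
\psi&=\sum_w\sum_{i\in T_w}\frac wk\big(1-\cos(\theta w^{-1/p}x_i)\big)+O_H(R^{-1}+U^{-\kappa})\notag\\
&=\sum_{i:\,t_i>0}t_iG_i+O_H(R^{-1}+U^{-\kappa}),\label{eq:step3}
\end{align}
where, with $g_\theta$ as in \eqref{eq:levy},
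\[
G_i=\frac1k\sum_{w\in\W,\ -H<\log(w/t_i)\le H}g_\theta\big(\log(w/t_i)\big).
\]

If $t_i\ge e^{-H}/d$, then $\W$ contains all powers of $1+1/k$ in $(e^{-H}t_i,e^Ht_i]$. Their logarithms have spacing $1/k+O(1/k^2)$, and $g_\theta$ and $g_\theta'$ are $O_H(1)$ on $[-H,H]$. Hence $G_i=\int_{-H}^Hg_\theta+O_H(1/k)$.

For the other indices some nonnegative terms may be missing, so $0\le G_i\le c_p\theta_0^p+O_H(1/k)$. Their masses $t_i$ sum to at most $e^{-H}$. Finally, $g_\theta(y)\le\min(2e^y,\theta_0^2e^{-(2/p-1)y})$. Now \eqref{eq:levy} and \eqref{eq:step3} give
\begin{equation}\label{eq:psi}
\psi=c_p|\theta|^p+O\big(e^{-H}+e^{-(2/p-1)H}\big)+O_H\big(k^{-1}+R^{-1}+U^{-\kappa}\big).
\end{equation}

Choose first $H$, and then $k,U,R$, sufficiently large. Since $(1-\psi/R)^R\to e^{-\psi}$ uniformly for bounded $\psi$, the theorem follows from \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:psi}.
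\end{proof}

\subsection{The embedding}

Stability supplies the uniform integrability needed to pass from distributions to norms. This gives our main result.

\begin{theorem}\label{th:main}
Fix $0<q<p<2$ and $0<\varepsilon<1$. There is a deterministic algorithm that, given $d$, computes in time polynomial in $d$ a matrix $\bA\in\R^{N\times d}$ with $N\le C(p,q,\varepsilon)\,d$ such that
\[
(1-\varepsilon)\,m_q\|x\|_p\le\Big(\frac1N\sum_{j=1}^N|(\bA x)_j|^q\Big)^{1/q}\le(1+\varepsilon)\,m_q\|x\|_p\qquad\text{for all }x\in\R^d .
\]
Here $m_q^q$ is the $q$th absolute moment of the stable variable $Y$.
\end{theorem}

\begin{proof}
Let $\|x\|_p=1$ and $r=(p+q)/2$. For real $a$ we have
\[
\int_0^\infty(1-\cos\theta a)\,\theta^{-1-q}\,d\theta=K_q|a|^q,\qquad0<K_q<\infty .
\]
Consequently
\[
K_q\big(\|\bA x\|_{L^q}^q-m_q^q\big)=\int_0^\infty\big(e^{-c_p\theta^p}-\E\cos(\theta\bA x)\big)\,\theta^{-1-q}\,d\theta .
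\]
By Theorem \ref{th:stability} and $1-\cos a\le2|a|^r$, the bracket has modulus at most $C\min(\theta^r,1)$, with $C$ independent of the parameters. With the parameters of Theorem \ref{th:convergence}, it is at most $\eta$ on $[1/\theta_0,\theta_0]$. The integral therefore has modulus at most
\[
C\big(\theta_0^{-(r-q)}+\theta_0^{-q}\big)+\eta\,\theta_0^q/q .
\]
This is as small as we wish if we choose first $\theta_0$ large and then $\eta$ small. The bounds on $N$ and on the running time were obtained in Section \ref{sec:matrix}.
\end{proof}

\begin{remark}
The entries of $\bA$ are explicit integer combinations of the numbers $w^{-1/p}$. Rounding them to within $\varepsilon'/d$ changes each entry of $\bA x$ by at most $\varepsilon'\|x\|_p$. Hence the matrix in Theorem \ref{th:main} can be taken rational.
\end{remark}

The rows of $\bA$ can also be viewed as a deterministic sample from the product stable measure.

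\begin{corollary}
Fix $0<p<2$ and $\varepsilon>0$, and let $\mu_p^d$ be the law of $d$ independent copies of $Y$. One can compute in deterministic polynomial time $N\le C(p,\varepsilon)\,d$ points of $\R^d$ such that, for every half-space $E$, the fraction of the points lying in $E$ is within $\varepsilon$ of $\mu_p^d(E)$.
\end{corollary}

\begin{proof}
Take the rows of $\bA$. It suffices to compare, for $\|x\|_p=1$, the distribution function of the entries of $\bA x$ with that of $Y$. These entries are symmetrically distributed, so their characteristic function is $\E\cos(\theta\bA x)$. The distribution function of $Y$ is continuous. By L\'evy's continuity theorem there are thus $\eta$ and $\theta_0$ such that any law whose characteristic function is within $\eta$ of that of $Y$ on $[-\theta_0,\theta_0]$ has distribution function uniformly within $\varepsilon$ of that of $Y$. Apply Theorem \ref{th:convergence}.
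\end{proof}

\begin{corollary}\label{co:kashin}
Fix $1<r<2$. One can compute in deterministic polynomial time a $d$-dimensional subspace of $\R^N$, with $N\le C(r)\,d$, on which
\[
\|y\|_{L^1}\le\|y\|_{L^r}\le C(r)\|y\|_{L^1}.
\]
\end{corollary}

\begin{proof}
Choose a rational $p\in(r,2)$, and take the range of the matrix in Theorem \ref{th:main} with $q=1$ and $\varepsilon=1/2$. Theorem \ref{th:stability} gives $\|\bA x\|_{L^r}\le C\|x\|_p\le2Cm_1^{-1}\|\bA x\|_{L^1}$.
\end{proof}

\begin{remark}
Corollary \ref{co:kashin} covers all $r<2$, whereas the explicit subspaces of \cite{GMM} require $r<r_0$. On the other hand, those subspaces may have dimension close to $N$, while ours have dimension a small constant multiple of $N$.
\end{remark}

\section{Conclusions}

We have given a deterministic polynomial-time version of the Johnson--Schechtman theorem: for $0<q<p<2$, the space $\ell_p^d$ embeds with distortion $1+\varepsilon$ into $\ell_q^N$ with $N=O(d)$. The Weil points supply a nearly exact Gram matrix for a system of jump functions, as well as the signs of the compression matrices. Only Lemma \ref{le:box} is used about them, so other sample spaces with nearly independent coordinates could serve as well.

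The dependence on $d$ is optimal, but the constant is much larger than in the random construction, mainly because of the factor $(2Q)^R$. The result is therefore theoretical, and we report no numerical experiments. Reducing this constant to a power of $1/\varepsilon$ is a natural next question.

The Euclidean case is not settled here. At $p=2$ the integral in \eqref{eq:levy} diverges, and no bounded range of jump sizes carries the norm. A deterministic embedding of $\ell_2^d$ into $\ell_1^{O(d)}$ with bounded distortion would need a further idea.

\end{document}
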